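\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{H\"older continuity at singular times for the Landau--Lifshitz equation with Oseen--Frank energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The planar Landau--Lifshitz equation with Oseen--Frank energy has global weak solutions with finitely many singular points. We prove that these solutions are H\"older continuous at their singular times, for all data, if and only if the splay and twist constants agree. If they agree, every exponent below one is attained and the energy loss is quantized, whatever the bend constant. If they differ, an open set of data leads to a map that is continuous but not H\"older continuous of any order.
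\end{abstract}

\section{Introduction}

The damped Landau--Lifshitz equation for a field $n:\R^2\times[0,\infty)\to S^2$ with energy $E$ is
\begin{equation}\label{LL}
\p_tn=-\alpha\, n\times(n\times h)+\beta\, n\times h,\qquad h=-\frac{\delta E}{\delta n},\qquad \alpha>0,\quad\alpha^2+\beta^2=1 .
\end{equation}
For the Dirichlet energy and $\beta=0$ this is the harmonic map flow. In that case Struwe \cite{St} constructed global weak solutions with finitely many singular points. Guo--Hong \cite{GH} treated $\beta\ne0$, and Hong--Xin \cite{HX} treated the gradient flow of the Oseen--Frank energy.

The Oseen--Frank density is
\[
k_1(\dv n)^2+k_2|n\times\curl n|^2+k_3(n\cdot\curl n)^2+(k_2+k_4)\big({\rm tr}(\na n)^2-(\dv n)^2\big),
\]
where $\p_3n=0$ and $k_1,k_2,k_3>0$ are the splay, bend and twist constants. Put $k=\min\{k_1,k_3\}$ and $K=|k_1-k_3|$. Let $\ell=\dv n$ if $k_1>k_3$, and $\ell=n\cdot\curl n$ otherwise. The last term of the density is a null Lagrangian with integral zero. Replacing its coefficient by $k$ changes neither $E$ nor \eqref{LL}, and gives
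\begin{equation}\label{W}
W=G^{ij}(n)\,\p_in\cdot\p_jn+K\ell^2,\qquad G^{ij}=k\delta_{ij}+(k_2-k)n_in_j\quad(i,j=1,2).
\end{equation}
This is a positive definite quadratic form in $\na n$, and $E=\int W$. Let $H^1_{b_0}$ be the set of maps $n:\R^2\to S^2$ with $n-b_0\in H^1$. Our starting point is the main theorem of Pu--Wang--Wang.

\begin{Theorem}[\cite{PWW}]\label{old}
For $n_0\in H^1_{b_0}$, equation \eqref{LL} has a unique global weak solution that is smooth for $t>0$ apart from finitely many times $T_1<\dots<T_L$. At each $T_i$ the energy concentrates at finitely many singular points.
\end{Theorem}

By its construction, this solution is continuous in time with values in $L^2$, and with values in $H^1$ on each $[T_i,T_{i+1})$, where $T_0=0$. It satisfies $E(t)+\alpha\int_s^t\|\p_tn\|_2^2\le E(s)$ for $s<t$. We write $E_0=E(0)$.

Theorem \ref{old} gives only $n(\cdot,T_i)\in H^1_{b_0}$, and says nothing about the amount or the scale of the concentration. These questions are delicate already for the harmonic map flow. Topping \cite{T3} found a smooth target for which the map at the singular time is discontinuous, and conjectured continuity for analytic targets. Waldron \cite{W3} proved continuity for the target $S^2$, with a logarithmic modulus, using \cite{W2} and Struwe's monotonicity formula. H\"older continuity is known under an assumption on the blow-up rate \cite{W1}, and for almost-holomorphic flows (see \cite{HLS} and its references). The case of isolated bubbles is treated in \cite{RWW}. These results concern the Dirichlet energy. For \eqref{W} neither conformal invariance nor the monotonicity formula is available.

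Set
\[
E_*=4\pi\int_{-1}^1\sqrt{k\,\big(ks^2+k_2(1-s^2)\big)}\,ds .
\]
Our results are the following.

\begin{Theorem}\label{main}
Let $k_1=k_3$, with $k_2>0$ arbitrary. Let $T$ be a singular time of the solution in Theorem \ref{old}, and $x_0$ a singular point at that time.
\begin{enumerate}
\item[(i)] The lost energy $m=\lim_{r\to0}\lim_{t\uparrow T}\int_{B_r(x_0)}W$ is a positive integer multiple of $E_*$. Hence the solution has at most $E_0/E_*$ singular points in all.
\item[(ii)] $n(\cdot,T)\in C^{0,\gamma}(\R^2)$ for every $\gamma<1$.
\item[(iii)] For every $\gamma\in(\frac12,1)$ we have $\displaystyle\lim_{t\uparrow T}\int_{|x-x_0|<(T-t)^\gamma}W\,dx=m$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{counter}
Let $k_1\ne k_3$, and let $b_0\ne-e_3$ be close enough to $-e_3$. For a nonempty open set of data in $H^1_{b_0}$, the solution has a first singular time $T<\infty$, with a single singular point $x_0$. The map $n(\cdot,T)$ is continuous and $n(x_0,T)=-e_3$, but for small $r$
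\[
\osc_{B_r(x_0)}n(\cdot,T)\ \ge\ \exp\big(-C|\log r|^{2/3}\big).
\]
In particular $n(\cdot,T)$ is not H\"older continuous of any order.
\end{Theorem}

\begin{Remark}\rm
Both theorems hold for every $\alpha>0$. Together they show that H\"older continuity at singular times holds for all data exactly when $k_1=k_3$. In the isotropic case, the solutions of Wei--Zhang--Zhou \cite{WZZ} concentrate at the scale $(T-t)|\log(T-t)|^{-2}$, so the exponent in (iii) cannot exceed one. We do not settle the endpoint $\gamma=1$, or continuity for all data when $k_1\ne k_3$. Nor do we construct singular solutions for $k_1=k_3\ne k_2$.
\end{Remark}

For Theorem \ref{main} we push the energy forward to the sphere and use integrality of the multiplicity, adapting Allard's strong constancy lemma \cite{Al}. Splitting the energy by orientation and estimating the smaller part goes back to Belavin--Polyakov \cite{BP} and Topping \cite{T1,T2}. The second moment of the energy is also used in \cite{W3}. Theorem \ref{counter} rests on the fact that, for $k_1\ne k_3$, a minimizing bubble of degree one must be attached at the value $-e_3$. These bubbles are the escaped profiles of Cladis--Kl\'eman \cite{CK}. The neck estimate we use is modelled on Qing--Tian \cite{QT}.

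Section 2 contains estimates valid for all constants. Theorem \ref{main} is proved in Section 3 and Theorem \ref{counter} in Section 4. The minimizing bubbles are classified in the Appendix.

\section{A priori estimates}

Let $\tau=\tau(n)$ be the tangential part of $h$, and let $W^i=\p W/\p(\p_in)$. Then \eqref{LL} reads $\p_tn=\alpha\tau+\beta n\times\tau$, so $|\tau|=|\p_tn|$. For Lipschitz $\phi$ with compact support,
\begin{equation}\label{local}
\frac d{dt}\int\phi W=-\alpha\int\phi|\p_tn|^2-\int\p_i\phi\,W^i\cdot\p_tn .
\end{equation}
The stress tensor $S^i_j=W^i\cdot\p_jn-W\delta^i_j$ is trace free and satisfies $\p_iS^i_j=\tau\cdot\p_jn$. We set
\[
\sigma=\sqrt{\det G},\qquad J=n\cdot(\p_1n\times\p_2n),\qquad W_\pm=\tfrac12G^{ij}\p_in\cdot\p_jn\pm\sigma J\ge0 .
\]
Then $\sigma J$ is a null Lagrangian and $E_*=2\int_{S^2}\sigma$.

Implicit constants depend on $k_1,k_2,k_3,\alpha,E_0$. We denote by $\phi_r$ a standard radial cut-off, equal to $1$ on $B_r$ and supported in $B_{2r}$. We denote by $\psi$ one equal to $1$ on $B_{1/2}$ and supported in $B_{3/4}$. We use the classical fact that continuous $H^1$ weak solutions of $\tau=0$ are real analytic \cite{Gi,Mo}.

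\begin{Lemma}[Small energy]\label{small}
There is $\epsilon_1>0$ such that, if $n$ is smooth, $0\le\zeta\le1$ is a cut-off and $\int_{{\rm supp}\,\zeta}|\na n|^2\le\epsilon_1$, then
$\int\zeta^4|\na^2n|^2\lesssim\int\zeta^4|\tau|^2+|\na\zeta|^2|\na n|^2$.
\end{Lemma}
\begin{proof}
Multiply $h=\tau+(h\cdot n)n$ by $\p_j(\zeta^4\p_jn)$, whose normal component is $-\zeta^4|\na n|^2$. Integration by parts and the convexity of $W$ give the claim with the extra term $\int\zeta^4|\na n|^4$. This term is at most $C\|\na(\zeta^2|\na n|^2)\|_1^2\lesssim\epsilon_1\int\zeta^4|\na^2n|^2+|\na\zeta|^2|\na n|^2$, and is absorbed.
\end{proof}

Fix a singular time $T$. For $R^2$ at most the distance from $T$ to the previous singular time (or to $0$), define the scale invariant quantity
\[
Y(x_0,R)^2=\int_{B_R(x_0)}|\na n(T)|^2+\int_{T-R^2}^T\int_{B_R(x_0)}|\p_tn|^2 .
\]
It tends to $0$ as $R\to0$, uniformly in $x_0$.

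\begin{Lemma}[The limit of the energy]\label{limit}
As $t\uparrow T$, $W(n(t))\,dx\rightharpoonup W(n(T))\,dx+\sum m_l\delta_{x_l}$, where the $x_l$ are the singular points and $m_l\gtrsim\epsilon_1$. Suppose that $\omega$ has compact support $\Omega$, that $|\omega|+R|\na\omega|\lesssim1$, and that $\omega$ vanishes at all $x_l$. Then
\begin{equation}\label{weight}
\sup_{T-R^2\le t\le T}\int\omega^2W\lesssim\int_\Omega|\na n(T)|^2+\int_{T-R^2}^T\int_\Omega|\p_tn|^2 .
\end{equation}
\end{Lemma}
\begin{proof}
The limit measure exists by \eqref{local}, and it dominates $W(n(T))\,dx$. If its mass at $x$ is below $c\epsilon_1$, Lemma \ref{small} gives $n\in L^2_tH^2_x$ near $(x,T)$. Since $\p_tn\in L^2$, the solution is then continuous into $H^1$ near $x$ up to time $T$. This proves the first claim. For \eqref{weight}, integrate \eqref{local} with $\phi=\omega^2$ from $t$ to $T$. The last term is at most $C(\sup_t\int\omega^2W)^{1/2}(\iint_\Omega|\p_tn|^2)^{1/2}$, and is absorbed.
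\end{proof}

Translate and rescale so that $x_0=0$, $T=0$, $R=2$. Suppose that $B_2\setminus\{0\}$ contains no singular point. Let $m\ge0$ be the mass at $0$, and let $Y\ge Y(0,2)$. Take $\omega=\min\{|x|,2-|x|\}_+$ in \eqref{weight}, apply Poincar\'e's inequality to $n(0)$, and use \eqref{local}. We obtain $b\in S^2$ such that, for $-1\le t<0$ and $r\le\frac12$,
\begin{equation}\label{moment}
\big\||x|\na n(t)\big\|_{L^2(B_1)}+\|n(t)-b\|_{L^2(B_1)}\lesssim Y,\qquad\Big|\int\phi_rW(n(t))-m\Big|\le C_rY^2 .
\end{equation}

For $b\in S^2$ let $\mathcal C_b=\{y\in S^2:|y+b|<\frac12\}$. Fix a smooth $\chi_b\ge0$ on $S^2$ with integral $1$, supported in $\{|y+b|<\frac1{10}\}$. There is a tangent vector field $X_b$ on $S^2$, with bounds uniform in $b$, such that
\begin{equation}\label{Xb}
\dv(\sigma X_b)=\sigma-\tfrac12E_*\chi_b,\qquad X_b(y)=\tfrac12(y-b)+O(|y-b|^2).
\end{equation}
Indeed, the right side of the equation has mean zero, and the $1$-jet at $b$ can be adjusted by adding a field $\sigma^{-1}y\times\na g$. We call a compactly supported Lipschitz function $0\le\phi\le1$ \emph{admissible} for $(n,b)$ if $|n-b|\le\frac12$ on $\{0<\phi<1\}$.

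\begin{Lemma}[The local degree]\label{degree}
If $n$ is smooth and $\phi$ is admissible, then
$\dist\big(2\int\phi\,\sigma J,\,E_*\Z\big)\lesssim\int|\na\phi||\na n||n-b|$.
\end{Lemma}
\begin{proof}
Write $2\sigma=2\dv(\sigma X_b)+E_*\chi_b$. The form $\dv(\sigma X_b)(n)J\,dx$ is the differential of the pull-back of a $1$-form of size $O(|y-b|)$. The integral $\int\phi\chi_b(n)J$ is the degree of $n|_{\{\phi>0\}}$ over $\mathcal C_b$.
\end{proof}

\section{H\"older continuity when $k_1=k_3$}

In this section $K=0$, so $W=W_++W_-$.

\subsection{Quantization of the energy}

Let $s_1\ge s_2$ be the singular values of $F=\na n\,G^{1/2}$. Then $\{W_+,W_-\}=\{\frac12(s_1\pm s_2)^2\}$. Put
\[
\Theta=s_1^2-s_2^2=2\sqrt{W_+W_-},\qquad P^i_\pm=\frac{\p W_\pm}{\p(\p_in)}=G^{ij}\p_jn\mp\sigma\varepsilon^{ij}\,n\times\p_jn ,
\]
where $\varepsilon$ is antisymmetric with $\varepsilon^{12}=1$. Direct computation gives
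\begin{equation}\label{alg}
\begin{gathered}
W_\pm=2\sigma(\pm J)_++O(\Theta),\qquad |S|\lesssim\Theta,\qquad\det S=-\Theta^2,\\
G^{-1}_{ij}P^i_\pm\cdot P^j_\pm=4W_\pm,\qquad n\times P^i_\pm=\pm\sigma^{-1}(G\varepsilon)^{ij}P^j_\pm .
\end{gathered}
\end{equation}
For a tangent field $X$ on $S^2$, let $\na^\circ X$ be the trace free symmetric part of its covariant derivative, and let $\dv_\sigma X=\sigma^{-1}\dv(\sigma X)$.

\begin{Lemma}[The first variation]\label{first}
For smooth $n$, with $X$ and its derivatives evaluated at $n$,
\[
\p_i(P^i_\pm\cdot X)=\tfrac12\tau\cdot X+(\dv_\sigma X)W_\pm+O\big(\Theta(|X|+|\na^\circ X|)\big).
\]
\end{Lemma}
\begin{proof}
Let $\delta$ denote the derivative when $n$ is composed with the flow of $X$. As $\sigma J$ is a null Lagrangian, the left side equals $\frac12\tau\cdot X+\delta W_\pm$. We have $\delta(\sigma J)=(\dv_\sigma X)\sigma J$ and
\[
\delta W=(\dv_\sigma X)W+2\,{\rm tr}(\na^\circ X\,FF^T)+{\rm tr}(QF^TF),\qquad Q=\sigma G^{-1/2}\p_X(G/\sigma)G^{-1/2}.
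\]
The matrix $Q$ is trace free because $\det(G/\sigma)=1$. The trace free parts of $FF^T$ and $F^TF$ are $O(\Theta)$.
\end{proof}

In particular, for $e\in\R^3$ and $X=\sigma(b)\sigma(y)^{-1}e\times y$ we have $\dv_\sigma X=0$, and so
\begin{equation}\label{flux}
\p_i(W^i\cdot X)=\tau\cdot X+O\big(\Theta(|X|+|\na^\circ X|)\big).
\end{equation}

\begin{Lemma}[Quantization]\label{quant}
If $n$ is smooth and $\phi$ is admissible for $(n,b)$, there are integers $N_\pm$ such that
\[
\int\phi W_\pm=N_\pm E_*-\frac12\int\phi\,\tau\cdot X_b-\int\p_i\phi\,P^i_\pm\cdot X_b+O\Big(\int\phi\big(\Theta|n-b|+|\tau||n-b|^2\big)\Big).
\]
\end{Lemma}
\begin{proof}
Let $M$ be the error integral. For $y\in\mathcal C_b$, let $N(y)$ count the points with $\phi(x)=1$, $n(x)=y$ and $\pm J(x)>0$. We have $|n-b|>\frac32$ on $n^{-1}(\mathcal C_b)$, so $\phi\in\{0,1\}$ there. Integrate Lemma \ref{first} for $X_b$ against $\phi$. By \eqref{Xb}, \eqref{alg} and the area formula, we obtain the claim with $\bar N=\int\chi_bN$ in place of $N_\pm$. It remains to show that $\dist(\bar N,\Z)\lesssim M$.

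For $X$ supported in $\mathcal C_b$, the same computation gives $|\int N\dv(\sigma X)|\lesssim M\|X\|_{C^1}$. Take a chart in which ${\rm supp}\,\chi_b\subset B_1$ and $B_3\subset\mathcal C_b$. There $\na N=\dv A+B$, where $A$ and $B$ are measures of mass $O(M)$. Mollify $N,A,B$, and set
\[
w=\Delta^{-1}\dv\big(\dv(\eta A^\epsilon)+\eta B^\epsilon\big),
\]
where $\eta$ is a cut-off equal to $1$ on $B_2$ and supported in $B_{5/2}$. The Calder\'on--Zygmund weak $(1,1)$ inequality gives $|\{|w|>s\}\cap B_1|\lesssim M/s$.

Both $w$ and $\na N^\epsilon$ are $O(M)$ as distributions of fixed order, and $N^\epsilon-w$ is harmonic in $B_2$. Hence $|\na(N^\epsilon-w)|\lesssim M$ in $B_1$. Averaging against $\chi_b$ yields $|N^\epsilon-w-\int\chi_bN^\epsilon|\lesssim M$ in $B_1$. Letting $\epsilon\to0$, we find that $|N-\bar N|\lesssim M$ on a set of positive measure. Since $N$ takes integer values, the proof is complete.
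\end{proof}

\begin{Lemma}\label{meyers}
For each $\Lambda$ there is $q\in(2,3)$ with the following property. Put $q'=\frac q{q-1}$, $\nu=1-\frac2q$ and $\frac1p=\frac12+\frac1q$. Let $F_1,F_2$ be compactly supported Lipschitz vector fields on $\R^2$ with $|F_1|^2+|F_2|^2\le\pm\Lambda\det(F_1,F_2)$, for a fixed sign. Let $f=(\dv F_1,\dv F_2)$. Then
\[
\|F\|_{q'}\le C\int|x|^\nu|f|,\qquad\|F\|_q\le C\|f\|_p .
\]
\end{Lemma}
\begin{proof}
Up to sign, $F_2=A(x)F_1^\perp$ with $A$ measurable, bounded and uniformly elliptic. By Meyers' theorem \cite{Me}, there is $q\in(2,3)$ such that, for $s\in\{q,q'\}$, every $V$ with $\na V\in L^s(\R^2)$ and $\dv(A\na V)=\dv M$ satisfies $\|\na V\|_s\le C\|M\|_s$. If $f_j=\dv M_j$, then $(F_1-M_1)^\perp=\na V$ and $\dv(A\na V)=\dv(M_2-AM_1^\perp)$. Hence $\|F\|_s\le C\sup\{|\int fg|:\|\na g\|_{s'}\le1\}$. Now use $\int f=0$, together with Morrey's inequality for $s=q'$ and Sobolev's inequality for $s=q$.
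\end{proof}

By \eqref{alg}, the lemma applies, after multiplication by a cut-off, to the columns of $S$. It also applies to the pair $P_\pm\cdot e$, $P_\pm\cdot(e\times n)$, for a fixed vector $e$. We fix one $q$ that works for all of these.

For the rest of this subsection, $n$ is a smooth map on $\bar B_1$ with bounded energy, $Y$ is small, and
\begin{equation}\label{hyp}
\big\||x|\na n\big\|_2+\|n-b\|_2\lesssim Y,\qquad d:=\|\tau\|_2,\qquad\kappa:=Y^{-1/2}\|n-b\|_4\lesssim1 .
\end{equation}
Since $\||x|^\nu\na n\|_2\lesssim Y^\nu$, Lemma \ref{meyers} applied to $S$ gives
\begin{equation}\label{Theta}
\|\Theta\|_{L^{q'}(B_{3/4})}\lesssim(d+Y)Y^\nu .
\end{equation}
Interpolation gives $\|n-b\|_q\lesssim Y^{2/q}\kappa^{2\nu}$.

Suppose that $d\le Y^{1/2}$. By Lemma \ref{small}, $\phi_r$ is admissible for each fixed $r\le\frac14$ once $Y$ is small. Let $\phi=\phi_{1/4}$. Add the two formulas of Lemma \ref{quant}, and use \eqref{flux} with $e=b$. For some integer $N$ we get
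\begin{align}
\int\phi W-NE_*+\frac12\int\big(\phi\,\tau+\p_i\phi\,W^i\big)\cdot(n-b)&=O\big((d+Y)Y\kappa^{2\nu}\big),\label{A1}\\
\int\big(\phi\,\tau+\p_i\phi\,W^i\big)\cdot\big(b\times(n-b)\big)&=O\big((d+Y)Y\kappa^{2\nu}\big).\label{A2}
\end{align}
These identities are useful when $\kappa$ is small. The next lemma treats the opposite case, in which there is a bubble at the scale $Y$.

\begin{Lemma}\label{bubble}
Let $n_j$ satisfy \eqref{hyp} with $Y_j\to0$, $\sup_jd_j/Y_j<\infty$ and $\inf_j\kappa_j>0$. Along a subsequence, and for one choice of the sign, there is $C$ such that for all $r\le\frac14$
\[
\limsup_j\,Y_j^{-2}\dist\Big(\int\phi_rW_\pm(n_j),\,E_*\Z\Big)\le Cr^{2\nu}.
\]
\end{Lemma}
\begin{proof}
\emph{Step 1. The bubble.} Put $U_j(x)=n_j(Y_jx)$ on $B_{1/Y_j}$. By \eqref{hyp} and \eqref{Theta}, the norms $\||x|\na U_j\|_2$ and $\|U_j-b_j\|_2$ are bounded, and
\begin{equation}\label{resc}
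\|\tau(U_j)\|_2+\|\Theta(U_j)\|_{L^{q'}(B_{3/(4Y_j)})}\le CY_j^2 .
\end{equation}
By Lemma \ref{small}, a subsequence converges to a map $U$, weakly in $H^2_{loc}$ outside a finite set $\Sigma$. Let $b=\lim b_j$. The Sobolev inequality on dyadic annuli gives $\int_{|x|>M}|U_j-b_j|^4\lesssim M^{-2}$. As $\|U_j-b_j\|_4=\kappa_j$, we have $U\not\equiv b$. Since $U-b\in L^2$, the map $U$ is not constant.

Outside $\Sigma$, $U$ is analytic and $W_+W_-=0$. So one factor vanishes identically, say $W_-$; the other case is symmetric. Then $W=2\sigma J$. On a disc $B$ of radius $\rho$ with small energy, the isoperimetric inequality on $S^2$ gives $\int_BW\lesssim\rho\int_{\p B}|\na U|^2$. By Morrey's growth lemma $U$ is continuous across $\Sigma$, hence analytic on $\R^2$. At $a\in\Sigma$, the leading Taylor term of $U-U(a)$ solves $W_-=0$ with frozen coefficients. In suitable linear coordinates it is therefore a complex monomial. Thus, in a punctured neighbourhood of $a$,
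\[
\na U\ne0,\qquad|U-U(a)|\le C|x-a||\na U| .
\]

\emph{Step 2. A cut-off.} Fix a small $s$. On the annulus $s<|x-a|<2s$, the $U_j$ converge uniformly, and the $\na U_j$ converge in $L^2$ and are bounded in $H^1$. Hence $\na U_j-\na U$ is uniformly $o(1)$ on a union of circles whose radii have measure at least $s/2$. On these circles $W_+(U_j)\gtrsim|\na U|^2$, so $|P_-(U_j)|\lesssim\Theta(U_j)/|\na U|$.

Choose $\zeta_j$ equal to $0$ on the discs $B_s(a)$, $a\in\Sigma$, and to $1$ outside the discs $B_{2s}(a)$, with $|\na\zeta_j|\le2/s$ and $\na\zeta_j$ supported on these circles. Near each $a$, for large $j$,
\begin{equation}\label{cut}
|\na\zeta_j||P_-|\le C_s\Theta,\qquad|\na\zeta_j||P_-||U_j-U(a)|\le C\Theta,
\end{equation}
where $C$ does not depend on $s$. Apply Lemma \ref{quant} on each $B_{2s}(a)$, with $b=U(a)$ and $\phi=1-\zeta_j^2$. By \eqref{cut} and \eqref{resc},
\begin{equation}\label{inner}
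\dist\Big(\int(1-\zeta_j^2)W_-,\,E_*\Z\Big)\le C\sum_a\int_{B_{2s}(a)}(|\tau|+\Theta)\le Cs^{2/q}Y_j^2 .
\end{equation}

\emph{Step 3. The exterior.} We have $\int_{{\rm supp}\,\zeta_j}W_-(U_j)\to0$, by strong convergence on compact sets and the bound on $\||x|\na U_j\|_2$. Return to the original variables. The first inequality in \eqref{cut} is unchanged by this. By Lemma \ref{first}, the divergences of $P_-\cdot e$ and $P_-\cdot(e\times n_j)$ are $O(|\tau|+\Theta+W_-)$. Lemma \ref{meyers}, \eqref{Theta} and $p<q'$ now give
\[
\|\psi\zeta_jP_-\|_q\le CY_j+C_sY_j^{1+\nu}+o(1)\,\|\psi\zeta_jP_-\|_q .
\]
By H\"older's inequality, $\limsup Y_j^{-2}\int\phi_r\zeta_j^2W_-\le Cr^{2\nu}$, with $C$ independent of $s$. Add \eqref{inner} and let $s\to0$.
\end{proof}

\subsection{The decay estimate}

We first prove Theorem \ref{main}(i). Rescale at a singular point, taking the radius $R$ small, and choose a time at which $d\lesssim Y$. Then \eqref{moment} and \eqref{A1} give $\dist(m,E_*\Z)\lesssim Y^2$. Letting $R\to0$ shows that $m\in E_*\Z$. By Lemma \ref{limit}, each singular point lowers the energy by at least $m\ge E_*$, and (i) follows.

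\begin{Proposition}\label{decay}
For each $\gamma<1$ there are $\theta,\epsilon>0$ such that the following holds. If $B_R(x_0)\setminus\{x_0\}$ contains no singular point at time $T$ and $Y(x_0,R)\le\epsilon$, then $Y(x_0,\theta R)\le\theta^\gamma Y(x_0,R)$.
\end{Proposition}
\begin{proof}
Fix a small $\theta$, to be chosen at the end, and suppose that no $\epsilon$ works. After rescaling we have counterexamples $n_j$ with $x_0=0$, $T=0$, $R=2$ and $Y_j=Y(0,2)\to0$. They satisfy \eqref{moment} with masses $m_j\in E_*\Z$ and points $b_j\to b$. We pass to subsequences freely.

\emph{Step 1. The linear limit.} Put $v_j=(n_j-b_j)/Y_j$ and $\tau_j=\tau(n_j)/Y_j$. The $v_j$ are bounded in $H^1(-1,0;L^2(B_1))$. By Lemma \ref{small}, they are also bounded in $L^2_tH^2_{loc}(B_1\setminus\{0\})$. So they converge to a map $v$ with values in $T_bS^2$, weakly in $L^2(B_1)$ for each $t$, and strongly in $L^2_tH^1_{loc}(B_1\setminus\{0\})$. Moreover $\tau_j\rightharpoonup\tau_\infty$, and $\p_tv=\alpha\tau_\infty+\beta b\times\tau_\infty$.

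Divide \eqref{flux} by $Y_j$ and test it with functions that are independent of $x$ near $x=0$. The error vanishes in the limit, by \eqref{Theta}. Hence, for a.e.\ $t$, we have $2G^{il}(b)\p_i\p_lv=\tau_\infty$ in $B_{3/4}\setminus\{0\}$, with no point source at $0$. Subtract an $H^2$ solution of this equation. The difference solves the homogeneous equation in the punctured disc, lies in $L^2$, and has no logarithmic term, so it extends across $0$.

Thus $v$ solves the complex heat equation $\p_tv=2(\alpha+\beta b\times)G^{il}(b)\p_i\p_lv$ in $B_{3/4}\times(-1,0)$. It is smooth there up to $t=0$, and
\begin{equation}\label{lin}
|\na v|+|\p_tv|\le C_0\quad\text{on }B_{1/2}\times[-\tfrac12,0],
\end{equation}
with $C_0$ independent of $\theta$.

\emph{Step 2. The defects.} Let $\phi=\phi_{1/4}$ and $W_b=G^{il}(b)\p_iv\cdot\p_lv$. Define
\[
\mu=\lim\Big(\int\phi|\p_t(v_j-v)|^2dx\Big)dt,\qquad e_0=\lim\int\phi\big(Y_j^{-2}W(n_j(0))-W_b(0)\big)\ge0 ,
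\]
where $\mu$ is a measure on $[-1,0]$. Compare \eqref{local} for $n_j$ with the same identity for $v$. The terms containing $\na\phi$ converge, so for a.e.\ $t$
\begin{equation}\label{e}
e(t):=e_0+\alpha\mu([t,0])=\lim Y_j^{-2}\Big(\int\phi W(n_j(t))-m_j\Big)-\int\phi W_b(t),
\end{equation}
and the convergence is bounded.

The functions $\int\phi|v_j-v|^2$ and $\kappa_j^4=Y_j^{-2}\int_{B_1}|n_j-b_j|^4$ are equicontinuous in $t$. Let $M(t)$ and $\kappa(t)^4$ be their uniform limits. Since $v_j(0)$ is bounded in $H^1$, we have $M(0)=0$.

We claim that $e=0$ on $(-1,0)$. Otherwise, as $e$ is nonincreasing, there is $t_0\in(-1,0]$ such that $e>0$ on $(-1,t_0)$ and $e=0$ on $(t_0,0]$. Then $\mu((t_0,0])=0$, and hence $M(t_0)=0$.

\emph{Step 3. We have $\kappa=0$ on $(-1,t_0)$.} Suppose not. By Fatou's lemma, there is $t<t_0$ with $\kappa(t)>0$ such that \eqref{e} holds and, along a subsequence, $\tau_j(t)$ is bounded in $L^2(B_1)$ and $v_j(t)\to v(t)$ in $H^1_{loc}(B_1\setminus\{0\})$. The last property lets us replace $\phi$ by $\phi_r$ in \eqref{e}. Write $W=2W_\pm\mp2\sigma J$ and use Lemmas \ref{bubble} and \ref{degree}. By \eqref{moment}, the multiple of $E_*$ nearest to $\int\phi_rW$ is $m_j$. Therefore
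\[
e(t)\le Cr^{2\nu}+C\int|\na\phi_r||\na v||v|\le C(r^{2\nu}+r).
\]
Letting $r\to0$ gives $e(t)=0$, a contradiction.

\emph{Step 4. Logarithmic convexity.} Let $I=(t_1,t_2)\subset(-1,t_0)$. Divide \eqref{A1} and \eqref{A2} by $Y_j^2$ and integrate over $I$. The times with $d_j>Y_j^{1/2}$ have measure $O(Y_j)$ and contribute $o(1)$. At the other times $NE_*=m_j$, by \eqref{moment}. The errors vanish by Step 3. Subtracting the corresponding exact identities for $v$, we obtain
\[
\lim\int_I\!\int\phi\,(\tau_j-\tau_\infty)\cdot(v_j-v)=-2\int_Ie,\qquad\lim\int_I\!\int\phi\,(\tau_j-\tau_\infty)\cdot\big(b\times(v_j-v)\big)=0 .
\]
We have $\p_tv_j\cdot v_j=\alpha\tau_j\cdot v_j-\beta\tau_j\cdot(b_j\times v_j)$, and likewise for $v$. It follows that $M'=-4\alpha e$ on $(-1,t_0)$. In particular $M>0$ there.

Since $|\tau_j|=|\p_tv_j|$ and $|\tau_\infty|=|\p_tv|$, the Cauchy--Schwarz inequality gives $(2\int_Ie)^2\le\mu(\bar I)\int_IM$. So $\mu\ge4e^2M^{-1}dt$ as measures. As $de=-\alpha\mu$, this yields
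\[
d\log e\le-4\alpha eM^{-1}dt=d\log M .
\]
Thus $e/M$ is nonincreasing, and $M'\ge-CM$ near $t_0$. This contradicts $M(t_0)=0$, and proves the claim.

Consequently $e_0=0$ and $\mu((-1,0])=0$. Both $\na v_j(0)$ and $\p_tv_j$ therefore converge strongly near the origin. By \eqref{lin}, the ratio $Y(0,2\theta)/Y_j$ converges to a number at most $C\theta$. This is a contradiction if $\theta$ was chosen with $C\theta<\theta^\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Part (i) was proved above. Iterating Proposition \ref{decay} gives $Y(x_l,r)\le Cr^\gamma$ at each singular point $x_l$. The same bound holds uniformly at points a fixed distance away from the singular points.

Let $\rho=|x-x_l|$ be small. For $r\ge\rho/2$ we have $Y(x,r)\le Y(x_l,3r)\le Cr^\gamma$. For $r<\rho/2$, iteration from the scale $\rho/2$ gives $Y(x,r)\le C(r/\rho)^\gamma\rho^\gamma$. So $\int_{B_r(x)}|\na n(T)|^2\le Cr^{2\gamma}$ for all $x$, and Morrey's lemma gives (ii).

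For (iii), use \eqref{moment} at the scale $R=\sqrt{T-t}$. It shows that $\int\phi_{R/2}(x-x_0)W\to m$ and
\[
\int_{B_R(x_0)}|x-x_0|^2|\na n(t)|^2\le C(T-t)^{1+\gamma}.
\]
Hence the energy in $(T-t)^\gamma<|x-x_0|<R$ is $O((T-t)^{1-\gamma})$. \qed

\section{Loss of H\"older continuity when $k_1\ne k_3$}

Now $K>0$. Write $e_-=-e_3$ and
\[
H=W-2\sigma J=2W_-+K\ell^2=|\Psi(n,\na n)|^2,\qquad\Psi=\big(\tfrac1{\sqrt2}G^{-1/2}P_-,\ \sqrt K\,\ell\big).
\]
The map $\Psi(y,P)$ is smooth in $y$ and linear in $P$. Its linearization at $n$ is $D_n\xi=\Psi(n,\na\xi)+\Psi_y(n,\na n)\xi$. Maps of degree one in $H^1_{b_0}$ satisfy $E=E_*+\int H$. The proof of Theorem \ref{counter} uses two results.

\begin{Lemma}[Ground states]\label{ground}
There are two analytic maps $U^\pm:\R^2\to S^2$ of degree one with $H\equiv0$. They satisfy $|U^\pm-e_-|\approx(1+|x|)^{-1}$ and $|\na U^\pm|\approx(1+|x|)^{-2}$. Every nonconstant analytic map with $H\equiv0$ has the form $U^\pm((x-a)/\lambda)$. For $U=U^\pm$, the tangent fields $\xi\in H^1_{loc}$ with $D_U\xi=0$ are spanned by $\p_1U$, $\p_2U$ and $x\cdot\na U$.
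\end{Lemma}

\begin{Proposition}\label{stab}
There is $C$ such that each $\eta>0$ admits $\delta>0$ with the following property. Let $n$ be smooth on $\bar B_1$ and $b\in S^2$. Put $d=\|\tau\|_2$ and $A=\|n-b\|_{H^1(B_1\setminus B_{1/4})}$. Suppose that
\[
d+A+\|n-b\|_2\le Y\le\delta,\qquad\int_{B_1}H\le\delta,\qquad\Big|\int_{B_1}W-E_*\Big|\le\frac{E_*}2 .
\]
Then $|b-e_-|\le\eta$ and
\[
\int_{B_1}H\le C\Big(d^2+A^2+\frac{|b-e_-|^2}{|\log Y|}\Big)+\eta Y^2 .
\]
\end{Proposition}

Applying the proposition twice gives the following consequence.
\begin{equation}\label{attach}
\text{If a sequence satisfies the hypotheses for $\eta=1$, and $Y\to0$, then $b\to e_-$.}
\end{equation}
Indeed, the first application shows that $\int H\to0$, and then any $\eta$ is allowed. Proposition \ref{stab} is proved in Section 4.2 and Lemma \ref{ground} in the Appendix. We first deduce the theorem from them.

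\subsection{Proof of Theorem \ref{counter}}

\emph{Step 1. The data.} Define the large number $L$ by $|b_0-e_-|=L^{-1}\sqrt{\log L}$. Let $U=U^+$, and let $n_0$ be the projection to $S^2$ of
\[
e_-+\phi_L\,(U-e_-)+(b_0-e_-)\min\Big\{1,\frac{\log^+|x|}{\log L}\Big\}.
\]
Then $n_0\in H^1_{b_0}$ has degree one, equals $U$ on $B_1$, and satisfies $\|n_0-b_0\|_1\lesssim L$. Since $\Psi(U,\na U)=0$,
\[
E_0-E_*=\int H(n_0)\lesssim\int|\na(n_0-U)|^2+|\na U|^2|n_0-U|^2\lesssim L^{-2}.
\]
The argument below applies equally to all data close enough to $n_0$ in $H^1$. Up to the first singular time $T$ the degree is one, so $\int H(n(t))\lesssim L^{-2}$.

\emph{Step 2. We have $T<\infty$.} Suppose that $T=\infty$. Since $\p_tn\in L^2$, we have $\|n(t)-b_0\|_2=o(\sqrt t)$. Apply \eqref{local} on $(t_0,t)$, with a cut-off to the exterior of a ball of radius comparable to $\sqrt t$. The energy outside $B_{\sqrt t/4}$ at time $t$ is at most $o(1)+C(\int_{t_0}^\infty\|\p_tn\|_2^2)^{1/2}$, and so it tends to $0$. Choose $t_j\to\infty$ with $t_j\|\tau(t_j)\|_2^2\to0$. Then \eqref{attach}, applied to $n(\sqrt{t_j}\,x,t_j)$, gives $b_0=e_-$. This is a contradiction.

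Let $x_0$ be a singular point at time $T$, with mass $m$. Apply Lemma \ref{degree} on shrinking balls, at times where $d\lesssim Y$. By \eqref{moment}, $m=NE_*+\lim\int\phi H$ with $N\in\Z$. As $\epsilon_1\lesssim m\le E_0$ and $0\le\int\phi H\lesssim L^{-2}$, we get $N=1$ and $m\ge E_*$. Hence $x_0$ is the only singular point, and
\begin{equation}\label{rest}
\|\na n(T)\|_2^2+\int_0^T\|\p_tn\|_2^2\lesssim L^{-2}.
\end{equation}
On $B_1$, the map $n(T)$ is close to a constant in $L^2$ and $n_0$ is not. So $1\lesssim\|n(T)-n_0\|_2\lesssim\sqrt T/L$.

For $R\le R_0:=\sqrt T$, put $Y(R)=Y(x_0,R)$. Let $D(R)$ be the distance from $e_-$ to the mean of $n(T)$ over $B_R(x_0)$. By \eqref{rest}, $R_0\gtrsim L$ and the bound on $\|n_0-b_0\|_1$, we have $D(R_0)=|b_0-e_-|+O(L^{-1})$. Therefore
\begin{equation}\label{start}
Y(R_0)\lesssim L^{-1}\lesssim D(R_0)\,|\log D(R_0)|^{-1/2}.
\end{equation}

\emph{Step 3. Hole filling.} Rescale so that $R=2$, $x_0=0$, $T=0$, and put $Z^2=Y(2)^2-Y(\frac18)^2$. By \eqref{weight}, the energy in $B_1\setminus B_{1/4}$ is $O(Z^2)$ for all $t\in[-1,0]$. Choose $t\in(-1,-\frac12)$ with $d\lesssim Z$, and then $b\in S^2$ with $A\lesssim Z$. By \eqref{moment}, $\|n(t)-b\|_{L^2(B_1)}\lesssim Y(2)$, and $|b-e_-|=D(2)+O(Y(2))$. For large $L$, Proposition \ref{stab} applies with $Y=CY(2)$.

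By \eqref{local}, Lemma \ref{degree} and $m\ge E_*$,
\[
Y(\tfrac18)^2\lesssim\int\psi W(n(t))-m+CZ^2\le\int\psi H(n(t))+CZ^2 .
\]
Insert Proposition \ref{stab} and move the multiple of $Y(\frac18)^2$ to the left side. For small $\eta$ and large $L$ we obtain
\begin{equation}\label{rec}
Y(R/16)\le\vartheta\,Y(R)+C\frac{D(R)}{|\log Y(R)|^{1/2}},\qquad|D(R/16)-D(R)|\le CY(R).
\end{equation}
Here $\vartheta<1$ and $C$ are independent of $\eta$ and $L$, and the second estimate is Poincar\'e's inequality. We also get $D(R)\le\eta+C/L$ for all $R$. Finally, $D(R)\to0$ as $R\to0$, by \eqref{attach}.

\emph{Step 4. Iteration.} Let $Y_j$ and $D_j$ be the values at $R=16^{-j}R_0$. Fix $\Lambda\ge2C/(1-\vartheta)$ larger than the constant in \eqref{start}. Then take $\eta$ small and $L$ large, so that all the $D_j$ are small. We claim that
\[
Y_j\le\Lambda D_j|\log D_j|^{-1/2}.
\]
This holds for $j=0$. If it holds for $j$, then $Y_j\le D_j$, and \eqref{rec} gives
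\[
D_{j+1}=D_j\big(1+O(\Lambda|\log D_j|^{-1/2})\big),\qquad Y_{j+1}\le\tfrac{1+\vartheta}2\Lambda D_j|\log D_j|^{-1/2}.
\]
The claim follows for $j+1$.

Thus $|\log D_{j+1}|^{3/2}\le|\log D_j|^{3/2}+C$, and $D_j\ge\exp(-Cj^{2/3})$ for large $j$. The means of $n(T)$ over $B_R(x_0)$ converge to $e_-$, so the oscillation on $B_R(x_0)$ is at least $D(R)$. This proves the stated lower bound.

\emph{Step 5. Continuity.} Repeat Step 3 on a ball that does not contain $x_0$. Now $m=0$ and the energy is small, so Lemma \ref{small} and Poincar\'e's inequality give $\int_{B_1}W(n(t))\lesssim Z^2$. Hence $Y(x,R/16)\le\vartheta'Y(x,R)$ with $\vartheta'<1$. By Morrey's lemma, $n(T)$ is continuous away from $x_0$. For $\rho=|x-x_0|$ small, $|n(x,T)-e_-|\le D(2\rho)+CY(2\rho)$, which tends to $0$. \qed

\subsection{Proof of Proposition \ref{stab}}

It suffices to consider sequences with $\delta\to0$. We omit the index and pass to subsequences freely.

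\emph{Step 1. One bubble.} By Lemmas \ref{small} and \ref{degree}, $\int_{B_1}W\to E_*$. Take the least radius of a ball centred in $\bar B_{1/2}$ on which $\int|\na n|^2=\epsilon_1$. This radius tends to $0$, since otherwise Lemma \ref{small} would make the energy tend to $0$. After rescaling by it, the maps converge weakly in $H^2_{loc}$ to a nonconstant map with $H\equiv0$. By Lemma \ref{ground}, this map is a ground state, and it carries all the energy.

Thus $\xi=n-U$ satisfies $\|\na\xi\|_{L^2(B_1)}\to0$, where $U=U^\pm((x-a)/\lambda)$, $\lambda\to0$ and $|a|\le\frac14+o(1)$. By the implicit function theorem we may adjust $a$ and $\lambda$ so that $\xi(a+\lambda\,\cdot)$ is orthogonal in $L^2(B_1)$ to the three kernel elements of Lemma \ref{ground}.

\emph{Step 2. No neck.} For $\lambda\le s\le\frac13$ put
\[
g(s)=\|\na n\|_{L^2(s/2<|x-a|<2s)},\qquad\varpi(s)=(\lambda/s)^{1/4}+s^{1/4}.
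\]
We claim that $g/\varpi$ is bounded. Otherwise its maximum tends to infinity and is attained at some $s$ with $s\to0$ and $s/\lambda\to\infty$. Then $g(s)\to0$.

For suitable $c\in S^2$, the maps $(n(a+sx)-c)/g(s)$ converge in $H^1_{loc}(\R^2\setminus\{0\})$, by Lemma \ref{small}. The limit $v$ is nonconstant and takes values in a tangent plane. It is critical for the frozen quadratic form $W_c$, and $|x||\na v|\lesssim\max\{|x|,|x|^{-1}\}^{1/4}$. We have $\p_i(S^i_j(x-a)_j)=\tau\cdot((x-a)\cdot\na n)$, whose absolute value has integral $O(sd)=o(g(s)^2)$ over $B_{2s}(a)$. In the limit,
\begin{equation}\label{poh}
\int_{\p B_1}\big(x_iW_c^i\cdot(x\cdot\na v)-W_c\big)=0 .
\end{equation}

The growth bound gives $\p_iW^i_c=F\delta_0$ on $\R^2$ for some vector $F$. By homogeneity of $\delta_0$, the map $x\cdot\na v$ is an entire solution. It grows sublinearly, so it equals a constant $c'$. Hence $v=c'\log|x|+v_0(x/|x|)$. Integration by parts on an annulus gives $c'\cdot F=2\int_{\p B_1}W_c$. The left side of \eqref{poh} therefore equals $\int_{\p B_1}W_c>0$. This contradiction proves the claim.

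Summing over dyadic annuli with Lemma \ref{small}, we see that $n$ has oscillation $O(M^{-1/4})$ on $M\lambda\le|x-a|\le1/M$. For fixed $M$, we have $n-U\to0$ uniformly inside this region, and $n-b\to0$ uniformly outside it in $B_{3/4}$. Hence
\[
b\to e_-,\qquad\|\xi\|_{L^\infty(B_{3/4})}\to0 .
\]
Since $U^\pm-e_-\notin L^2$, it also follows that $\lambda=o(\|n-b\|_2)=o(Y)$.

\emph{Step 3. Stability.} Put $\epsilon=d+A+\lambda+|b-e_-||\log\lambda|^{-1/2}$ and $\|f\|_*=\|\na f\|_2+\||\na U|f\|_2$, with norms taken on $B_{3/4}$. Let $w$ be $b-e_-$ times the logarithmic cut-off that vanishes for $|x-a|\le\sqrt\lambda$ and equals $1$ for $|x-a|\ge\frac18$. Put $\zeta=\psi(\xi-w)$. Then
\[
\|\xi-\zeta\|_*\lesssim\epsilon,\qquad\|\zeta\|_\infty\to0 .
\]
We claim that $Z:=\|\zeta\|_*=O(\epsilon)$. This finishes the proof, because $\int_{B_1}H\lesssim\|\xi\|_*^2+A^2$ and $\lambda=o(Y)$.

Suppose instead that $\epsilon=o(Z)$. Let $X=\zeta-(\zeta\cdot n)n$. Use Taylor's formula, the identities $\Psi(U,\na U)=0$ and $\xi\cdot n=-\xi\cdot U=\frac12|\xi|^2$, and the uniform smallness of $\xi$ and $\zeta$. They give, in $L^2(B_{3/4})$,
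\[
\Psi(n,\na n)=D_U\zeta+o(Z),\qquad D_nX=D_U\zeta+o(Z).
\]
Since $\sigma J$ is a null Lagrangian, $2\int\Psi(n,\na n)\cdot D_nX=-\int\tau\cdot X=O(dZ)$. Hence $\|D_U\zeta\|_2=o(Z)$.

The fields $Z^{-1}\zeta(a+\lambda\,\cdot)$ converge weakly in $H^1_{loc}$ to a tangent field in the kernel of $D_{U^\pm}$. By orthogonality, this field is zero. Their gradients are bounded in $L^2$ and $|\na U^\pm|\lesssim(1+|x|)^{-2}$, so $\||\na U|\zeta\|_2=o(Z)$. It follows that both $\Psi(U,\na\zeta)$ and $U\cdot\na\zeta$ are $o(Z)$ in $L^2$. Therefore
\[
\int W(U,\na\zeta)=2\int\sigma(U)\,U\cdot(\p_1\zeta\times\p_2\zeta)+o(Z^2).
\]
After an integration by parts, the integral on the right is $O(\int|\na U||\zeta||\na\zeta|)=o(Z^2)$. So $\|\na\zeta\|_2=o(Z)$ as well, which contradicts the definition of $Z$. \qed

\appendix
\section{The ground states}

We prove Lemma \ref{ground}.

\emph{Step 1. The first order system.} Where $n\ne\pm e_3$, write $n=(\sin f\,e,\cos f)$ with $e=(\cos\chi,\sin\chi)$. Let $D_1=e\cdot\na$ and $D_2=e^\perp\cdot\na$. Put $a_i=D_if$, $c_i=\sin f\,D_i\chi$ and $\Gamma=k\cos^2f+k_2\sin^2f$. Then
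\[
\begin{gathered}
2W_-=(\sqrt\Gamma\,a_1-\sqrt k\,c_2)^2+(\sqrt\Gamma\,c_1+\sqrt k\,a_2)^2,\\
\dv n=a_1\cos f+c_2,\qquad n\cdot\curl n=c_1\cos f-a_2 .
\end{gathered}
\]
Note that $\sqrt\Gamma+\sqrt k\cos f>0$. If $k_1<k_3$, the equation $\Psi=0$ is therefore equivalent, through linear combinations with smooth coefficients, to
\begin{equation}\label{sys}
D_1\chi=0,\qquad D_2f=0,\qquad D_1f=\Phi(f)D_2\chi,
\end{equation}
with $\Phi=\sqrt{k/\Gamma}\,\sin f$. If $k_1>k_3$, it is equivalent to $a_1=c_2=0$ and $\sqrt\Gamma c_1=-\sqrt ka_2$. After renaming $\chi-\pi/2$ as $\chi$, and rotating $e$ accordingly, this is again \eqref{sys}, now with $\Phi=\sqrt{\Gamma/k}\,\sin f$.

\emph{Step 2. Classification.} In both cases $\Phi>0$ on $(0,\pi)$, $\Phi'(0)=1$ and $\Phi'(\pi)=-1$. Let $rf_0'=\Phi(f_0)$ with $f_0(1)=\pi/2$. In polar coordinates $(r,\theta)$, define $U^+$ and $U^-$ by $f=f_0(r)$, with $\chi=\theta$ and $\chi=\theta+\pi$ respectively. These maps are Lipschitz, have degree one and have the stated decay. They satisfy $H\equiv0$, so they solve $\tau=0$ and are analytic.

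Conversely, take a nonconstant analytic solution and an open set where $\sin f\ne0$ and $\na n\ne0$. There $D_1f\ne0$. The first equation in \eqref{sys} says that the unit field $e$ is locally a gradient $\na\rho$. The second says that $f=f(\rho)$. By the third, each level curve of $\rho$ has constant nonzero curvature $f'/\Phi(f)$. So the level curves are arcs of concentric circles, and the map equals some $U^\pm((x-a)/\lambda)$ on an open set. By analyticity it does so everywhere.

\emph{Step 3. The kernel.} The system is invariant under $\chi\mapsto\chi+\pi$, so it suffices to linearize at $U^+$. Let $g$ and $\omega$ be the variations of $f$ and $\chi$. For $r>0$,
\[
\omega_r+\frac\omega r=0,\qquad g_\theta=rf_0'\,\omega,\qquad rg_r=\Phi'(f_0)g+\Phi(f_0)\omega_\theta .
\]
The first two equations give $\omega=B'(\theta)/r$ and $g=f_0'B(\theta)+g_0(r)$, with $B$ of mean zero. We have $rf_0''=\Phi'(f_0)f_0'-\Phi(f_0)/r$. So the third equation reduces to $B''=-B$ and $rg_0'=\Phi'(f_0)g_0$. The kernel thus has dimension at most three. It contains the independent fields $\p_1U$, $\p_2U$ and $x\cdot\na U$. \qed

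\begin{thebibliography}{99}
\bibitem{Al} W. K. Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, Proc. Sympos. Pure Math. 44 (1986).
\bibitem{BP} A. A. Belavin and A. M. Polyakov, Metastable states of two-dimensional isotropic ferromagnets, JETP Lett. 22 (1975).
\bibitem{CK} P. E. Cladis and M. Kl\'eman, Non-singular disclinations of strength $S=+1$ in nematics, J. Physique 33 (1972).
\bibitem{Gi} M. Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton, 1983.
\bibitem{GH} B. Guo and M.-C. Hong, The Landau--Lifshitz equation of the ferromagnetic spin chain and harmonic maps, Calc. Var. 1 (1993).
\bibitem{HLS} Y. He, Z. Li and C. Song, Refined analysis on finite-time singularities of almost-holomorphic harmonic map flow, arXiv:2610.34132.
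\bibitem{HX} M.-C. Hong and Z. Xin, Global existence of solutions of the liquid crystal flow for the Oseen--Frank model in $\R^2$, Adv. Math. 231 (2012).
\bibitem{Me} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, Ann. Scuola Norm. Sup. Pisa 17 (1963).
\bibitem{Mo} C. B. Morrey, \emph{Multiple Integrals in the Calculus of Variations}, Springer, 1966.
\bibitem{PWW} X. Pu, M. Wang and W. Wang, The Landau--Lifshitz equation of the ferromagnetic spin chain and Oseen--Frank flow, arXiv preprint, February 2016.
\bibitem{QT} J. Qing and G. Tian, Bubbling of the heat flows for harmonic maps from surfaces, Comm. Pure Appl. Math. 50 (1997).
\bibitem{RWW} M. Rupflin, A. Waldron and S. Woodward, Topping's conjecture for solutions of harmonic map flow with isolated bubbles, arXiv:2610.13746.
\bibitem{St} M. Struwe, On the evolution of harmonic mappings of Riemannian surfaces, Comment. Math. Helv. 60 (1985).
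\bibitem{T1} P. Topping, Rigidity in the harmonic map heat flow, J. Differential Geom. 45 (1997).
\bibitem{T2} P. Topping, Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow, Ann. of Math. 159 (2004).
\bibitem{T3} P. Topping, Winding behaviour of finite-time singularities of the harmonic map heat flow, Math. Z. 247 (2004).
\bibitem{W1} A. Waldron, Strict type-II blowup in harmonic map flow, arXiv:2112.14255.
\bibitem{W2} A. Waldron, \L ojasiewicz inequalities for maps of the 2-sphere, arXiv:2312.16686.
\bibitem{W3} A. Waldron, Weighted \L ojasiewicz inequalities and regularity of harmonic map flow, arXiv:2504.07054.
\bibitem{WZZ} J. Wei, Q. Zhang and Y. Zhou, Finite-time singularity formations for the Landau--Lifshitz--Gilbert equation in dimension two, arXiv:2210.05800.
\end{thebibliography}
\end{document}
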